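# Unique tensor factorization and rigidity for Leavitt path algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a unique factorization theorem for tensor products of purely infinite simple Leavitt path algebras of finite graphs. It classifies finite tensor products of Leavitt algebras over every field; in particular $L_2\otimes L_2\not\cong L_2\otimes L_3$. We also prove that $L_2\otimes L_2$ does not embed in $L_2$. This settles two open problems on these tensor products. Finally, we show that the Cartan determinant conjecture implies a negative answer to the algebraic Kirchberg–Phillips question.

## 1. Introduction

Let $K$ be a field and $\otimes=\otimes_K$. We write $L(E)$ for the Leavitt path algebra of a graph $E$, with the conventions of [CMMS]. For $2\le n<\infty$, $L_n$ is the algebra of one vertex with $n$ loops. A finite graph $E$ is *SPI* if $L(E)$ is simple and purely infinite. Put $d(E)=\det(1-A_E)$, where $A_E$ is the adjacency matrix. The symbol $\sim$ denotes $K$-linear Morita equivalence.

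Clark, Martín Barquero, Martín González and Siles Molina [CMMS] determine the center $HH^0$ of every Leavitt path algebra. For SPI graphs the center is $K$ (first shown in [APC]), so it distinguishes none of these algebras. We show that a trivial center, combined with the higher Hochschild groups, forces strong rigidity.

### The questions and the best previous results

**Question 1** ([Ab, §6.5], [AAS, Question 7.3.4]). *Is $L_2\otimes L_2\cong L_2\otimes L_3$?*

Both algebras have zero K-theory, and both corresponding C\*-algebras are $\mathcal O_2$. Ara and Cortiñas [AC] proved that the number of tensor factors is a Morita invariant. Rigby [Ri], using work of Matui, excluded diagonal-preserving isomorphisms, and $*$-isomorphisms over $\mathbb Z$.

**Question 2** ([AC]). *Does $L_2\otimes L_2$ embed in $L_2$?*

Brownlowe and Sørensen [BS] excluded unital $*$-embeddings over $\mathbb Z$. Bilich, Hazrat and Nam [BHN] showed that the Weyl algebra does not embed in $L_2$ in characteristic zero. They record Question 2 as open.

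**Question 3** (the algebraic Kirchberg–Phillips question, [AALP]). *Does $(K_0,[1])$ classify the algebras of SPI graphs?*

By [ALPS], $(K_0,[1])$ together with $d(E)$ determines the algebra, so the issue is whether the sign of $d(E)$ is an invariant. The test case is $L_2$, with $d=-1$, against its Cuntz splice $L_{2-}$, with $d=1$. Both have $K_0=0$. The sign is preserved by diagonal-preserving isomorphisms and by $*$-isomorphisms over $\mathbb Z$, but not by homotopy equivalence; see [CH]. Bilich and Dor-On [BD] recently settled the graded classification problem.

### New results

Given SPI graphs $E_1,\dots,E_r$ and $J\subseteq\{1,\dots,r\}$, put $L_J=\bigotimes_{i\in J}L(E_i)$, with $L_\emptyset=K$.

**Theorem A (unique factorization).** *Let $C,D$ be arbitrary unital $K$-algebras with $C\otimes D\sim L(E_1)\otimes\cdots\otimes L(E_r)$. Then there are a subset $J$ and a finite-dimensional central division algebra $\Delta$ such that*
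$$C\sim L_J\otimes\Delta,\qquad D\sim L_{J^c}\otimes\Delta^{op}.$$
*If $\operatorname{Br}(K)=0$, every invertible bimodule implementing the equivalence is the tensor product of an invertible $(L_J,C)$-bimodule and an invertible $(L_{J^c},D)$-bimodule, for some $J$.*

The twist is unavoidable, since $\Delta\otimes\Delta^{op}\sim K$.

**Corollary B.**

1. *Let $\operatorname{Br}(K)=0$, for example $K$ algebraically closed or finite. For SPI graphs, $\bigotimes_{i=1}^rL(E_i)\sim\bigotimes_{j=1}^sL(F_j)$ if and only if $r=s$ and, after reordering, $L(E_i)\sim L(F_i)$ for all $i$.*
2. *Over any field, the rings $L_{m_1}\otimes\cdots\otimes L_{m_r}$ and $L_{n_1}\otimes\cdots\otimes L_{n_s}$ are Morita equivalent if and only if the multisets $\{m_i\}$ and $\{n_j\}$ coincide. In particular $L_2\otimes L_2\not\cong L_2\otimes L_3$.*

**Theorem C (non-embedding).** *For arbitrary graphs $E_1,\dots,E_r$, any $r+1$ commuting elements of $L(E_1)\otimes\cdots\otimes L(E_r)$ are algebraically dependent over $K$. There is no nonzero ring homomorphism $L_2\otimes L_2\to L_2$, even with coefficients in an arbitrary commutative unital ring.*

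If a finite-dimensional algebra $R$ has finite global dimension, its Cartan matrix $C_R$ has determinant $\pm1$. The *Cartan determinant conjecture* asserts that the determinant is $1$. It is known for global dimension two [Za], for positively graded algebras [Wi] and for representation-finite algebras [En]. It is open in general.

**Theorem D.** *Let $E,F$ be SPI graphs with $L(E)$ and $L(F)$ Morita equivalent. Then there is a finite-dimensional $\overline K$-algebra $R$ of finite global dimension such that*
$$d(E)=\det(C_R)\,d(F).$$

Thus an isomorphism $L_2\cong L_{2-}$ over any field would disprove the Cartan determinant conjecture. If the conjecture holds, Question 3 has a negative answer and, by [ALPS], the pair $(K_0,d)$ is a complete Morita invariant for SPI graphs.

The four statements above are unconditional. We do not settle Question 3 unconditionally.

Theorem A is an algebraic counterpart of the Ozawa–Popa theorem for II$_1$ factors [OP], and the boundedness condition in §4 is modeled on Popa's intertwining technique.

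## 2. Hochschild theory

Algebras in this section are unital. Call $R\neq0$ *smooth of dimension $d$* if it has a finite resolution by finitely generated projective modules over $R^e=R\otimes R^{op}$, the shortest having length $d$. Then
$$R^!:=\operatorname{Ext}^d_{R^e}(R,R^e)$$
is a nonzero bimodule. We use three standard facts; see [CE, Chapters IX and XI] for products.

**(H1)** Dualizing the last map of the resolution gives natural isomorphisms
$$H_d(R,Y)=\operatorname{Hom}_{R^e}(R^!,Y),\qquad HH^d(R)=R^!/[R,R^!].$$
We therefore regard $\omega\in HH_d(R)$ as a bimodule map $R^!\to R$. Up to a fixed sign, the cap product is $[\xi]\cap\omega=[\omega(\xi)]\in R/[R,R]$.

**(H2)** If $C,D$ are smooth, so is $C\otimes D$. Dimensions add, and $(C\otimes D)^!=C^!\otimes D^!$. The Künneth isomorphisms for $HH^*$ and $HH_*$ respect cup products, cap products and (H1), with the usual signs.

**(H3)** An invertible $(R,R')$-bimodule $X$ identifies the two categories of bimodules. It preserves smoothness, dimension, Hochschild homology and cohomology with coefficients, and the products. By (H1) and Yoneda's lemma there is an isomorphism
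$$R^!\otimes_RX\cong X\otimes_{R'}R'^!$$
under which $\omega\otimes1$ corresponds to $1\otimes\omega$, for every $\omega\in HH_d(R)=HH_d(R')$.

**Lemma 2.1.** *If $C\otimes D$ is smooth, so are $C$ and $D$.*

*Proof.* Tensoring with $D$ gives a map
$$\operatorname{Ext}^i_{C^e}(C,Y)\to\operatorname{Ext}^i_{(C\otimes D)^e}(C\otimes D,Y\otimes D).$$
It has a natural retraction: restrict to $C^e$, precompose with $C\to C\otimes D$, and apply a linear functional $D\to K$ sending $1$ to $1$. So the left side commutes with filtered colimits in $Y$ and vanishes for large $i$. These properties characterize modules with a finite resolution by finitely generated projectives [Br]. ∎

Let $\mathsf T(R)$ be the graded $HH^*(R)$-submodule of $HH_*(R)$ generated by $HH_d(R)$.

**Lemma 2.2.** *Let $R$ be simple, with center $K$, and smooth of dimension $d$. Suppose that $HH_0(R)\ne0$ and $HH_d(R)\ne0$. Then every degree-zero endomorphism $\tau$ of $\mathsf T(R)$ is a scalar.*

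*Proof.* Suppose $\sum_i\omega_i(\xi_i)=0$, with $\omega_i\in HH_d(R)$ and $\xi_i\in R^!$. Then $\sum_i[\xi_ia]\cap\omega_i=0$ for all $a\in R$. Applying $\tau$ shows that $z=\sum_i(\tau\omega_i)(\xi_i)$ satisfies $zR\subseteq[R,R]$. The elements with this property form a two-sided ideal, which is proper because $HH_0(R)\neq0$. Hence $z=0$.

So $\sum\omega_i(\xi_i)\mapsto\sum(\tau\omega_i)(\xi_i)$ is a well-defined bimodule map. Its domain is a nonzero ideal, hence all of $R$. It is therefore multiplication by a central element $c\in K$. Thus $\tau=c$ on $HH_d(R)$, and so on $\mathsf T(R)$. ∎

## 3. Hochschild cycles in a Leavitt path algebra

Let $E$ be a finite graph, $L=L(E)$, and $S$ the span of the vertices. The following resolution is known; we include the short proof.

**Lemma 3.1.** *There is a projective bimodule resolution*
$$0\to\bigoplus_{v\text{ regular}}Lv\otimes vL\xrightarrow{\ \partial\ }L\otimes_SL\to L\to0,\qquad \partial(v\otimes v)=v\otimes v-\sum_{s(e)=v}e\otimes e^*.$$

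*Proof.* The kernel of multiplication represents derivations $\delta:L\to Y$ vanishing on $S$, through $x\mapsto1\otimes x-x\otimes1$. For $\xi\in\bigoplus_{v\text{ regular}}vYv$, the formulas
$$\delta_\xi(e)=\xi e,\qquad\delta_\xi(e^*)=-e^*\xi$$
respect the defining relations and give such a derivation.

A derivation vanishing on $S$ is determined by its values on edges. Indeed, if these vanish, then $\delta(e^*)f=0$ for all edges $f$, so $\delta(e^*)=0$. It follows that $\delta\mapsto\sum_e\delta(e)e^*$ is inverse to $\xi\mapsto\delta_\xi$. Yoneda's lemma gives the result. ∎

If $E$ has no sinks, $H_*(L,Y)$ is therefore computed by
$$1-\phi:\bigoplus_vvYv\to\bigoplus_vvYv,\qquad\phi(y)=\sum_ee^*ye.$$
In particular, $HH_1(L)$ is a **subspace** $Z=\ker(1-\phi)$ of $L$. The natural inclusion $H_1(L,Y)\subseteq Y$ is evaluation at an element $\xi_L\in L^!$, so
$$\omega(\xi_L)=\omega\qquad(\omega\in Z).\tag{1}$$

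A Morita equivalence of rings between tensor products of SPI algebras induces an automorphism of the center $K$. Composing with the inverse automorphism of the coefficients makes the equivalence $K$-linear. We use this without further comment.

Call a graph *standard* if $A_E-1$ has strictly positive entries. Then there is an edge from each vertex to each vertex, and each vertex has at least two loops.

**Lemma 3.2.** *For every SPI graph $E$ there is a standard graph $E'$ with $L(E')\sim L(E)$ and $d(E')=d(E)$.*

*Proof.* The matrix $A_E-1$ has a positive entry. Add large multiples of its column to the other columns, making its row positive. Then add large multiples of that row to the other rows. The result is $A_{E'}-1$ for a standard graph $E'$. These operations preserve $d$ and $K_0=\operatorname{coker}(1-A_E^t)$. By [ALPS], SPI graphs with isomorphic $K_0$ and equal $d$ have Morita equivalent algebras. ∎

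Products of subspaces always mean linear spans of products.

**Lemma 3.3.** *Let $E$ be standard.*

1. *$HH_0(L)\ne0$, $HH_1(L)\neq0$ and $\dim HH^1(L)\ge2$. In particular $L$ is smooth of dimension one.*
2. *If $G$ is the span of the edges and ghost edges, then $L=G^2Z^4G^2$.*

*Proof.* (1) The map $\phi$ preserves the grading and fixes each loop. It carries each degree-one element of $\bigoplus vLv$ into the span of the loops after finitely many steps. So $\lim_n\phi^n$ is defined in degree one, kills the image of $1-\phi$, and fixes the loops. Hence no loop lies in $[L,L]$.

Let $a\ne b$ be loops. If $\alpha\delta_{aa^*}+\beta\delta_{bb^*}$ is inner, then $\alpha a,\beta b\in[L,L]$, so $\alpha=\beta=0$.

Finally, $\phi$ rotates closed paths and commutes with the $K$-linear involution. So the sum $\omega_c$ of the distinct rotations of a closed path $c$ is a nonzero element of $Z$, as is $\omega_c^*$.

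(2) Let $\mu$ be a path of positive length ending at $v$. Choose an edge $e$ from $v$ to $s(\mu)$. Choose loops $a\ne b$ at $v$ such that $a$ is not the last edge of $\mu$. For $N>|\mu|+1$ put
$$u=a^Nba^N,\qquad w=u\,b\,e\,\mu .$$
The cyclic word $w$ has exactly two maximal runs of $a$ of length $N$, and all its other runs of $a$ are shorter. The two long runs are separated by $b$ on one side and by $be\mu$ on the other.

The rotations of $u$ are the words $a^iba^{2N-i}$. So the only occurrence of a rotation of $u$ in the cyclic word $w$ is the displayed one. Hence $\omega_u^*\omega_w=be\mu$, and
$$\mu=e^*b^*\omega_u^*\omega_w\in G^2Z^2.$$
The elements $\mu\nu^*$ with $|\mu|,|\nu|\ge1$ span $L$, which proves (2). ∎

## 4. Proof of Theorem A

By Lemma 3.2 we may assume that the $E_i$ are standard. Put $\mathcal M=\bigotimes_iL(E_i)$ and $\mathcal N=C\otimes D$, and let $X$ be an invertible $(\mathcal M,\mathcal N)$-bimodule.

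The algebra $\mathcal M$ is simple with center $K$, hence so are $\mathcal N$, $C$ and $D$. By Lemma 2.1 and (H2), $C$ and $D$ are smooth, of dimensions $p$ and $q$ with $p+q=r$. By Künneth, their Hochschild homology is nonzero in degree zero and in top degree. We identify the Hochschild groups of $\mathcal M$ and $\mathcal N$ using $X$.

### Step 1: the partition

Put $\mathfrak g_i=HH^1(L(E_i))$. As graded algebras,
$$\bigotimes_i(K\oplus\mathfrak g_i)=HH^*(C)\otimes HH^*(D).\tag{2}$$
Take $x,y\in\mathfrak g_i$. Write $x=x_C+x_D$ and $y=y_C+y_D$ in $HH^1(C)\oplus HH^1(D)$. The component of bidegree $(1,1)$ of the equation $xy=0$ is
$$x_C\otimes y_D=y_C\otimes x_D.$$
If $x_C$ and $x_D$ were both nonzero, this would force $y\in Kx$ for every $y$, contradicting $\dim\mathfrak g_i\ge2$. So $\mathfrak g_i\subseteq HH^1(C)\cup HH^1(D)$. A vector space is not the union of two proper subspaces, so $\mathfrak g_i$ lies in one of the two.

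Put $J=\{i:\mathfrak g_i\subseteq HH^1(C)\}$, $A=L_J$ and $B=L_{J^c}$. Then $HH^*(A)\subseteq HH^*(C)$ and $HH^*(B)\subseteq HH^*(D)$. By (2), both inclusions are equalities. Also $|J|\le p$ and $|J^c|\le q$, so $|J|=p$ and $|J^c|=q$.

### Step 2: top homology factors

Let $H=HH^*(A)=HH^*(C)$. The $H$-submodule generated by $HH_r(\mathcal M)$ has two descriptions. They give an isomorphism of graded $H$-modules
$$\theta:\mathsf T(A)\otimes HH_q(B)\to\mathsf T(C)\otimes HH_q(D),$$
where $H$ acts on the first factors.

Choose bases of $HH_q(B)$ and $HH_q(D)$. The matrix entries of $\theta$ and $\theta^{-1}$ are degree-zero homomorphisms between $\mathsf T(A)$ and $\mathsf T(C)$. Since $\theta^{-1}\theta=1$, there are entries $f$ of $\theta$ and $f'$ of $\theta^{-1}$ with $f'f\ne0$.

By Lemma 2.2, $f'f$ is a nonzero scalar. Then $ff'\neq0$, so it is a nonzero scalar too. Thus $f$ is an isomorphism, and by Lemma 2.2 every entry of $\theta$ is a multiple of $f$. Consequently there is a linear map $g$ with
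$$\theta(\alpha\otimes\beta)=f(\alpha)\otimes g(\beta)\qquad(\alpha\in HH_p(A),\ \beta\in HH_q(B)).\tag{3}$$

### Step 3: boundedness

Call a subspace $W\subseteq\mathcal M$ *$D$-bounded* if, for each $x\in X$, the space $Wx$ lies in a finitely generated right $D$-submodule of $X$. Finite-dimensional subspaces are $D$-bounded. So is the product of two $D$-bounded subspaces.

Fix $j\in J^c$. Fix nonzero top homology classes $\alpha$ of $A$ and $\beta$ of $L_{J^c\setminus\{j\}}$. Viewed as bimodule maps they are surjective, by simplicity. Together with (1), this gives $\xi\in\mathcal M^!$ such that
$$(\alpha\otimes\omega\otimes\beta)(\xi)=1\otimes\omega\otimes1\quad\text{for all }\omega\in Z_j:=HH_1(L(E_j))\subseteq L(E_j).$$

Given $x\in X$, use (H3) to write $\xi\otimes x=\sum_kx_k\otimes(\eta_k\otimes\zeta_k)$, a finite sum with $\eta_k\in C^!$ and $\zeta_k\in D^!$. Apply $\alpha\otimes\omega\otimes\beta$ and use (3):
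$$\omega x=\sum_kx_k\Big(f(\alpha)(\eta_k)\otimes g(\omega\otimes\beta)(\zeta_k)\Big)\in\sum_kx_k\,f(\alpha)(\eta_k)\,D.$$
The last module does not depend on $\omega$, so $Z_j$ is $D$-bounded. By Lemma 3.3(2), $L(E_j)$ is $D$-bounded. Hence **$B$ is $D$-bounded**. Symmetrically, **$A$ is $C$-bounded**.

### Step 4: the bimodule factors

Put $\mathcal A=A\otimes C^{op}$ and $\mathcal B=B\otimes D^{op}$. Since $X$ is invertible, it is a simple $\mathcal A\otimes\mathcal B$-module with endomorphism ring $K$.

Write $X=\epsilon\mathcal N^n$ and $\mathcal M=\epsilon M_n(\mathcal N)\epsilon$ for an idempotent matrix $\epsilon$. Step 3, applied to the columns of $\epsilon$, gives finite-dimensional subspaces $C_1\subseteq C$ and $D_1\subseteq D$ with
$$B\subseteq M_n(C_1\otimes D),\qquad A\subseteq M_n(C\otimes D_1).$$

Choose a functional $\lambda:C\to K$ such that $\tilde\lambda=\lambda\otimes1:\mathcal N^n\to D^n$ is nonzero on $X$. Then
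$$X_0=\{x\in X:\tilde\lambda(Bx)=0\}$$
is a proper $\mathcal B$-submodule. The subspace $C_0=\{c:\lambda(C_1c)=0\}$ has finite codimension in $C$, and $\epsilon(C_0\otimes D)^n\subseteq X_0$. So the surjection $\mathcal N^n\to X\to X/X_0$ factors through $((C/C_0)\otimes D)^n$.

In particular $X/X_0$ is finitely generated over $D$, and so it has a simple $\mathcal B$-quotient $Y_2$. Let $\pi:X\to Y_2$ be the quotient map. For each $x\in X$, the space $\mathcal Ax=AxC$ lies in $(C\otimes D_2)^n$ for some finite-dimensional $D_2\subseteq D$. The factorization above then gives
$$\dim\pi(\mathcal Ax)<\infty.\tag{4}$$

The $\mathcal B$-linear maps $\pi a$, for $a\in\mathcal A$, separate the points of $X$, because their common kernel is a proper $\mathcal A\otimes\mathcal B$-submodule. By (4), their restrictions to $\mathcal Bx$ span a finite-dimensional space. So $\mathcal Bx$ embeds in a finite power of $Y_2$.

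It follows that $X$ is a direct sum of copies of $Y_2$ as a $\mathcal B$-module, and $\pi$ has a $\mathcal B$-linear section $\iota$. Thus $Y_2$ is a nonzero finitely generated projective module over the simple ring $D$. It is therefore a progenerator.

We compute $\operatorname{End}_D(Y_2)$. Since $C$ is simple with center $K$, the density theorem shows that every linear map from a finite-dimensional subspace of $C$ to $C$ has the form $c\mapsto\sum c_i'cc_i$. Hence a $D$-endomorphism of $\mathcal N^n$ agrees, on any given finitely generated $D$-submodule, with a map $y\mapsto\sum m_iyc_i$, where $m_i\in M_n(\mathcal N)$ and $c_i\in C$.

Apply this to $\iota h\pi\epsilon$ on $\iota Y_2$, for $h\in\operatorname{End}_D(Y_2)$, and replace $m_i$ by $\epsilon m_i\epsilon\in A\otimes B$. We obtain
$$\operatorname{End}_D(Y_2)=B\cdot\pi\mathcal A\iota .$$
By (4), $\pi\mathcal A\iota$ is a finite-dimensional subspace of the division algebra $\Delta_2=\operatorname{End}_{\mathcal B}(Y_2)$. The algebra $B\otimes\Delta_2$ is simple, so it embeds in $\operatorname{End}_D(Y_2)$. Therefore $\Delta_2=\pi\mathcal A\iota$ and $\operatorname{End}_D(Y_2)=B\otimes\Delta_2$.

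So $D\sim B\otimes\Delta_2$ with $\Delta_2$ finite-dimensional, and $\Delta_2$ is central because $D$ is. Symmetrically, $X$ is a direct sum of copies of a simple $\mathcal A$-module $Y_1$, which implements $C\sim A\otimes\Delta_1$.

It remains to compare $\Delta_1$ and $\Delta_2$. The nonzero $\mathcal A$-module $\operatorname{Hom}_{\mathcal B}(Y_2,X)$ embeds in $X$ by evaluation at a generator, so it contains $Y_1$. This gives a nonzero $\mathcal A\otimes\mathcal B$-map $\rho:Y_1\otimes Y_2\to X$.

The bimodule $Y_1\otimes Y_2$ is invertible over $(\mathcal M\otimes\Delta_1\otimes\Delta_2,\ \mathcal N)$, hence simple over this pair. So the maps $\rho\delta$, with $\delta$ running through a basis of $\Delta_1\otimes\Delta_2$, have zero common kernel. Thus $Y_1\otimes Y_2\cong X^m$ as $\mathcal A\otimes\mathcal B$-modules, for some $m$. Taking endomorphism rings gives $\Delta_1\otimes\Delta_2\cong M_m(K)$, so $\Delta_2\cong\Delta_1^{op}$.

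If $\operatorname{Br}(K)=0$, then $\Delta_1=\Delta_2=K$ and $X\cong Y_1\otimes Y_2$. ∎

**Proof of Corollary B.** The "if" directions are clear. For (1), apply Theorem A with $C=L(F_1)$ and $D$ the product of the remaining factors. Comparing dimensions gives $|J|=1$, and we conclude by induction. For (2), extend scalars to $\overline K$, apply (1), and use $K_0(L_n)=\mathbb Z/(n-1)$. ∎

## 5. Proof of Theorem C

Detecting transcendence by global dimension after a scalar extension is an idea used by Resco [Re] for division algebras. The version below needs no flatness over the commutative subalgebra.

**Lemma 5.1.** *Let $R$ be a unital algebra of projective dimension at most $r$ over $R^e$. If $a_1,\dots,a_n\in R$ commute and are algebraically independent, then $n\le r$.*

*Proof.* Let $F=K(t_1,\dots,t_n)$. Extend scalars in a bimodule resolution of $R$ and tensor it with any module. This shows that $R_F=R\otimes F$ has left global dimension at most $r$.

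Put $C=K[a_1,\dots,a_n]$. The Koszul complex of the $t_i-a_i$ over $C[t]$ is a resolution of $C$ by free $C$-modules, so it stays exact after applying $R\otimes_C-$. Now invert the nonzero elements of $K[t]$. We get a free resolution of length $n$ of a left $R_F$-module $Y$, and
$$\operatorname{Ext}^n_{R_F}(Y,R_F)=F\otimes_{K[t]}\Big(R[t]\Big/\sum_i(t_i-a_i)R[t]\Big).$$
The quotient in brackets is $R$, with $h(t)$ acting as left multiplication by $h(a)$. By algebraic independence, the element $1$ is not torsion. So the Ext group is nonzero, and $n\le r$. ∎

Every finite subset of a Leavitt path algebra lies in a subalgebra isomorphic to the Leavitt path algebra of a finite graph [AAS, §1.6]. So we may assume that the $E_i$ are finite. (A relation found in such a subalgebra can be multiplied by a variable to remove its constant term.) The tensor product of the resolutions in Lemma 3.1 has length at most $r$, and Lemma 5.1 gives the first assertion.

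Now let $k$ be a commutative unital ring. Suppose that $L_{2,k}\otimes_kL_{2,k}\to L_{2,k}$ is a nonzero ring homomorphism. The image of $1$ is a nonzero idempotent. The $k$-module $L_{2,k}$ is free, and the coefficients of a nonzero idempotent cannot all be nilpotent. So this idempotent remains nonzero over $K=\operatorname{Frac}(k/\mathfrak p)$ for some prime ideal $\mathfrak p$.

The images of the generators then define a nonzero $K$-algebra map $L_{2,K}\otimes L_{2,K}\to L_{2,K}$. It is injective because its domain is simple. But for an edge $e$, the commuting elements $e\otimes1$ and $1\otimes e$ are algebraically independent. This contradicts the first assertion. ∎

## 6. Proof of Theorem D

We may assume that $K=\overline K$ and that $E,F$ are standard. Every finitely generated projective $L(E)$-module is a direct sum of modules $vL(E)$ [AMP]. So
$$L(F)\cong\operatorname{End}\Big(\bigoplus_v(vL(E))^{n_v}\Big).$$
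Since $vL(E)\cong\bigoplus_{s(e)=v}r(e)L(E)$, we can take all $n_v\ge1$. This endomorphism ring is the Leavitt path algebra of the graph obtained from $E$ by attaching, for each $v$, $n_v-1$ sources, each with one edge to $v$. Attaching these sources does not change $d(E)$.

We may therefore assume that $L=L(E)=L(F)$, where each graph is a standard graph, possibly with such sources attached.

Let $P\subseteq L$ be the subalgebra generated by the vertices and ghost edges of $E$. Let $I$ be its ideal generated by the ghost edges. Then $P$ is the path algebra of the opposite graph, so it is hereditary. The $P$-bimodules
$$P_m=\{a\in L:I^ma\subseteq P\}=\bigoplus_{|\mu|=m}\mu P$$
increase to $L$. Write $S',P',I',P'_m$ for the corresponding objects for $F$.

### 6.1 The two path algebras are commensurable

An *$E$-core* of a left $L$-module $T$ is a finite-dimensional $P$-submodule $V$ with $IV=V$ and $LV=T$. Define $F$-cores in the same way.

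We use a theorem of Ara and Brustenga [AB]: a left $L$-module is finitely presented and of finite length if and only if it is isomorphic to $L\otimes_PV$ for a finite-dimensional $P$-module $V$.

**Lemma 6.1.** *There is a finite-dimensional subspace $G\subseteq L$ with the following property. Whenever $T$ has an $E$-core $V$, it has an $F$-core $V'$ with $V'\subseteq GV$ and $V\subseteq GV'$.*

*Proof.* Tensoring Lemma 3.1 with $T$ gives a projective resolution $L\otimes_ST\to L\otimes_ST$ of $T$, with differential
$$a\otimes t\mapsto a\otimes t-\sum_e ae\otimes e^*t.$$
Every element of $T/V$ is killed by a power of $I$, so this differential is bijective on $L\otimes_S(T/V)$. Hence the subcomplex $L\otimes_SV\to L\otimes_SV$ also resolves $T$, and $T\cong L\otimes_PV$.

By [AB], applied to both graphs, $T$ is generated by a finite-dimensional $P'$-submodule. Multiplying it by a high power of $I'$ gives an $F$-core $V'$.

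Fix a comparison map from the bimodule resolution for $E$ to the one for $F$. In degree one it sends $1\otimes1$ into $L\otimes_{S'}G_1$, for some finite-dimensional $G_1=S'G_1$ independent of $T$. It induces a homotopy equivalence from the resolution on $L\otimes_SV$ to the resolution on $L\otimes_{S'}T$. In degree one, the image lies in $L\otimes_{S'}G_1V$.

Suppose $V'\not\subseteq G_1V$. Choose an $S'$-linear map $\lambda:T\to S'$ that vanishes on $G_1V$ but not on $V'$. It defines a $1$-cocycle $L\otimes_{S'}T\to L$ with zero pullback, so this cocycle is a coboundary. That is, there is an $S'$-linear map $h:T\to L$ with
$$\lambda(t)=h(t)-\sum_{f\in F^1}f\,h(f^*t).$$

Decompose $h|_{V'}\ne0$ as a finite sum $\sum h_n$, using the grading of $L(F)$. Since $\lambda$ takes values in degree zero, the lowest nonzero component is $h_0$. So the highest nonzero component $h_n$ has $n\ge0$. The equation in degree $n+1$ reads $\sum_f f\,h_n(f^*t)=0$ for $t\in V'$. Multiplying by each $f^*$ shows that $h_n$ vanishes on $I'V'=V'$, a contradiction.

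Thus $V'\subseteq G_1V$. Symmetrically $V\subseteq G_2V'$, and we take $G=G_1+G_2$. ∎

**Lemma 6.2.** *Let $v$ be a vertex of $E$ that is not a source, and let $a\in Lv$. If $aV\subseteq V$ for every $E$-core $V$ of every module, then $a\in P$.*

*Proof.* If there is a counterexample, multiplying it on the left by a suitable ghost path gives a counterexample in $P_1$. So assume $a\in P_1$. Choose $n\geq1$ such that every $e^*a$ is a combination of ghost paths of length less than $n$.

Fix a loop $g$ at $v$. For each path $\nu$ of length $n$ starting at $v$, choose an edge $e_\nu$ from $r(\nu)$ to $v$, and put $t_\nu=e_\nu\,\nu\,e_\nu\,g$. Define a $P$-module $V$ with the following basis:

- $[\nu]$, located at the vertex $r(\nu)$, for each path $\nu$ from $v$ with $|\nu|<n$;
- $\langle t\rangle$, located at the vertex $s(t)$, for each path $t$ of positive length that is a terminal segment of some $t_\nu$.

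Put $[\nu]=\langle t_\nu\rangle$ when $|\nu|=n$, and put $\langle v\rangle=[v]$. Ghost edges act on the basis by
$$e^*[\nu]=[\nu e]\quad(|\nu|<n),\qquad e^*\langle et\rangle=\langle t\rangle,$$
and by zero in all other cases.

Each $e^*$ is an injective partial map on the basis. Each basis vector is in the domain of some $e^*$ and in the image of some $e^*$. So $IV=V$, and no nonzero vector is killed by $I$. The maps $V\to P_m\otimes_PV$, given by $y\mapsto(\mu^*y)_{|\mu|=m}$, are therefore injective. Thus $V$ is an $E$-core of $L\otimes_PV$.

By hypothesis $y=a[v]$ lies in $V$. Each $e^*y=(e^*a)[v]$ lies in the span of the $[\nu]$ with $|\nu|<n$. By partial injectivity, $y$ involves no $\langle t\rangle$ with $|t|\ge2$. So $y=b[v]+c\langle g\rangle$, where $c\in K$ and $b\in Pv$ is a combination of ghost paths of length less than $n$.

The vectors $\nu^*[v]=[\nu]$ with $|\nu|\le n$ are linearly independent. Hence $e^*a=e^*(b+cg)$ for all $e$, and so $a=b+cg$. The degree-one component of $a$ is thus a multiple of $g$. This holds for each of two different loops $g$, so $c=0$. ∎

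**Proposition 6.3.** *For some $m$ we have $I^mP'\subseteq I$ and $I'^mP\subseteq I'$.*

*Proof.* Choose $k$ with $eG\subseteq P'_k$ for all edges $e$ of $E$. Then choose $m$ with $\mu G\subseteq P_m$ for all paths $\mu$ of length $k$ in $F$. For $V,V'$ as in Lemma 6.1,
$$P'eV\subseteq P'eGV'\subseteq P'_kV'=\sum_\mu\mu V'\subseteq P_mV.$$
So $I^mP'eV\subseteq V$, and Lemma 6.2 gives $I^mP'e\subseteq P$. Since $1=\sum ee^*$, we get $I^mP'\subseteq I$. The other inclusion follows by symmetry, after increasing $m$. ∎

### 6.2 A ring containing both path algebras as corners

Call a left ideal $U\subseteq P$ *open* if it contains a power of $I$. Equivalently, $LU=L$. An open left ideal has finite codimension and is finitely generated projective.

If $I^k\subseteq U$, every $P$-linear map $\psi:U\to P$ is right multiplication by $h=\sum_{|\mu|=k}\mu\,\psi(\mu^*)$. Indeed, the two maps agree on $I^k$, so each $\psi(u)-uh$ is killed by $I^k$ and is zero. A dual basis for $U$ therefore gives
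$$1=\sum_ih_iu_i,\qquad u_i\in U,\quad Uh_i\subseteq P.\tag{5}$$
The same statements hold for $P'$.

Put $N=I^mP'$ and $M=I'^mP$. These are open left ideals of $P$ and $P'$ respectively, with $NP'=N$ and $MP=M$. The ideals $NM\subseteq I$ and $MN\subseteq I'$ are open.

A *lattice* is a pair $\mathbf U=(U,U')$ of open left ideals of $P$ and $P'$ with $MU\subseteq U'$ and $NU'\subseteq U$. Put
$$\operatorname{Hom}(\mathbf W,\mathbf U)=\{a\in L:Wa\subseteq U,\ W'a\subseteq U'\},$$
with composition given by multiplication in $L$. The lattices $\mathbf P=(P,M)$ and $\mathbf P'=(N,P')$ satisfy
$$\operatorname{Hom}(\mathbf P,\mathbf U)=U,\qquad\operatorname{Hom}(\mathbf P',\mathbf U)=U'.$$

Take any finite list of lattices containing $\mathbf P$ and $\mathbf P'$. Let $\Gamma$ be the matrix ring whose entries are the Hom spaces between them, and let $p,p'$ be the diagonal idempotents of $\mathbf P,\mathbf P'$. Then
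$$p\Gamma p=P,\quad p'\Gamma p'=P',\quad p\Gamma p'=N,\quad p'\Gamma p=M.$$
Also $p\Gamma$ is a finitely generated projective left $P$-module. Put
$$\Lambda=\Gamma/\Gamma p\Gamma,\qquad\Lambda'=\Gamma/\Gamma p'\Gamma .$$

**Lemma 6.4.**

1. *A morphism $a:\mathbf W\to\mathbf U$ vanishes in $\Lambda$ exactly when it induces zero on $W'/MW\to U'/MU$. In particular $\Lambda$ is finite-dimensional.*
2. *Ext groups between $\Lambda$-modules are the same over $\Lambda$ and over $\Gamma$.*
3. *$\Gamma$ has finite right global dimension if and only if $\Lambda$ does.*

*The symmetric statements hold for $\Lambda'$, with $W/NW'\to U/NU'$ in (1).*

*Proof.* (1) If $a\in\operatorname{Hom}(\mathbf W,\mathbf P)\,U$, then $W'a\subseteq MU$. Conversely, suppose $W'a\subseteq MU$. By (5), $a=\sum(ah_i)u_i$, and each $ah_i$ lies in $\operatorname{Hom}(\mathbf W,\mathbf P)$. The quotients are finite-dimensional because $MW$ and $MU$ are open.

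(2) For any right $P$-submodule $H\subseteq L$, multiplication $H\otimes_PU\to L$ is injective, since (5) gives $b\otimes u=\sum_ibuh_i\otimes u_i$. So $\Gamma p\Gamma\cong\Gamma p\otimes_Pp\Gamma$. This idempotent ideal is therefore projective as a left $\Gamma$-module. Hence $\operatorname{Tor}_i^\Gamma(\Lambda,\Lambda)=0$ for $i>0$, which gives (2).

(3) "Only if" follows from (2). Conversely, for any right $\Gamma$-module $Y$, the kernel and cokernel of
$$Yp\otimes_Pp\Gamma\to Y\tag{6}$$
are $\Lambda$-modules. The source has projective dimension at most one, since $P$ is hereditary and $p\Gamma$ is flat over $P$. Taking $Y=\Gamma$ shows that $\Lambda$ has projective dimension at most two over $\Gamma$. So if $\Lambda$ has finite global dimension, (6) bounds the projective dimension of every $Y$. ∎

**Lemma 6.5.** *The list of lattices can be chosen so that $\Lambda'$ has finite global dimension.*

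*Proof.* We adapt Iyama's construction [Iy]. Write $\overline{\mathbf U}=U/NU'$, and identify morphisms that induce the same map on these finite-dimensional spaces. By Lemma 6.4(1), this is the passage to $\Lambda'$.

Define lattices $\mathbf U_i=(U_i,M)$ by $U_0=P$ and
$$U_{i+1}/NM=\overline{\mathbf U}_i\cdot\operatorname{rad}\operatorname{End}(\mathbf U_i).$$
The radical is nilpotent, so $\overline{\mathbf U}_n=0$ for some $n$. Take the list $\mathbf P',\mathbf U_0,\dots,\mathbf U_{n-1}$.

Let $\mathcal C_i$ be the Krull–Schmidt category obtained from $\mathbf U_i,\dots,\mathbf U_{n-1}$ by adjoining finite sums and summands. Then $\mathcal C_n=0$, and the algebra of $\mathcal C_0$ is Morita equivalent to $\Lambda'$.By construction, for $l\ge i$ the images of the morphisms $\mathbf U_i\to\mathbf U_l$ span $\overline{\mathbf U}_l$. So every radical morphism $\mathbf U_l\to\mathbf U_i$ has image in $\overline{\mathbf U}_{i+1}$. It then factors through $\mathbf U_{i+1}$, because these lattices have the same second component.

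Let $X$ be an indecomposable summand of $\mathbf U_i$ that is not in $\mathcal C_{i+1}$. Its idempotent restricts to $\mathbf U_{i+1}$ and cuts out an object $X'\in\mathcal C_{i+1}$, with a radical monomorphism $X'\to X$. By the previous paragraph, $\operatorname{rad}(-,X)\cong\operatorname{Hom}(-,X')$ on $\mathcal C_i$. So the simple contravariant $\mathcal C_i$-module at $X$ has projective dimension at most one.

Suppose that $\mathcal C_{i+1}$ has finite global dimension, and let $Y$ be a finite-dimensional $\mathcal C_i$-module. Restrict $Y$ to $\mathcal C_{i+1}$, take a finite projective resolution, and induce it to $\mathcal C_i$. The cone of the resulting map to $Y$ has bounded finite-dimensional homology vanishing on $\mathcal C_{i+1}$. This homology is filtered by the simple modules just considered, so $Y$ has finite projective dimension.

Descending induction finishes the proof, since the left and right global dimensions of a finite-dimensional algebra agree. ∎

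Fix such a list. By Lemma 6.4(3), used twice, both $\Lambda$ and $\Lambda'$ have finite global dimension.

### 6.3 One Euler form, computed twice

Let $\mathcal S$ be the Serre category of finite-dimensional right $\Gamma$-modules $Y$ such that $Yp$ is killed by a power of $I$. This is equivalent to requiring that $Yp'$ be killed by a power of $I'$. Indeed, $NM$ and $MN$ define the $I$-adic and $I'$-adic topologies, and
$$(MN)^{k+1}=M(NM)^kN,\qquad(NM)^{k+1}=N(MN)^kM.$$

For $v\in E^0$, let $S_v$ be the simple right $P/I$-module at $v$, and put $Y_v=S_v\otimes_Pp\Gamma\in\mathcal S$. Then $Y_vp=S_v$. By adjunction and flatness,
$$\operatorname{Ext}^*_\Gamma(Y_v,Y)=\operatorname{Ext}^*_P(S_v,Yp).\tag{7}$$

For $Y\in\mathcal S$, the source of (6) is filtered by the $Y_v$. So the $Y_v$ and the simple $\Lambda$-modules generate $K_0(\mathcal S)$. Applying the exact functor $Y\mapsto Yp$ shows that they form a basis.

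We claim that $\operatorname{Ext}_\Gamma^*(Y,W)$ has finite total dimension for all $Y,W\in\mathcal S$. We may assume $W$ simple. If $Wp$ and $Wp'$ were both nonzero, then $Wp=Wp\,NM\subseteq Wp\,I$, contradicting nilpotence. By symmetry, assume $Wp=0$. The claim holds for $Y=Y_v$ by (7), and for $\Lambda$-modules $Y$ by Lemma 6.4(2). The general case follows from (6).

So the Euler form
$$\chi(Y,W)=\sum_i(-1)^i\dim\operatorname{Ext}^i_\Gamma(Y,W)$$
is a bilinear form on the free abelian group $K_0(\mathcal S)$. Its determinant, including the sign, does not depend on the basis.

By (7), its matrix in the basis above is block triangular. The block of the $Y_v$ is the Euler matrix of the vertex simples of $P$, which is $1-A_E$ up to transposition. By Lemma 6.4(2), the other block is the inverse Cartan matrix of $\Lambda$, up to transposition. The same computation applies with $p'$ in place of $p$, so
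$$\frac{d(E)}{\det C_\Lambda}=\det\chi=\frac{d(F)}{\det C_{\Lambda'}}.$$
Both Cartan determinants are $\pm1$. Hence $R=\Lambda\times\Lambda'$ satisfies $d(E)=\det(C_R)\,d(F)$. ∎
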